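\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\MV}{\mathsf V}
\newcommand{\MS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Periodic Orbits of Convex Anisotropic Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huisken's monotonicity formula makes Rescaled Mean Curvature Flow a gradient flow and forces its tangent flows to be self-similar. We ask whether the same holds for mean curvature flow in a smooth, uniformly convex normed space. We show that it does not, in every dimension $n\ge2$, even for closed convex hypersurfaces. Following Angenent, Daskalopoulos and Sesum, we treat the rescaled flow as a semiflow on a space of convex sets with a weak topology, and we let the norm vary in the same topology. As the unit ball tends to a polytope, the semiflow collapses onto a system of ordinary differential equations. We find a polytope for which this system has a periodic orbit, and carry the orbit back to smooth norms by a fixed point argument. The resulting solution is a convex breather. It shrinks to a point without a limiting shape, none of its tangent flows is self-similar, and it rules out any monotonicity formula of Huisken's type for general norms.
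\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Anisotropic MCF and its rescaling}
By an \emph{anisotropy} we mean the support function $\gamma$ of an origin symmetric convex body $W\subset\R^{n+1}$ whose boundary is smooth and has positive curvature. The body $W$ is the \emph{Wulff shape}. A hypersurface with outer normal $\nu$ has anisotropic mean curvature $H_\gamma=\operatorname{div}(D\gamma\circ\nu)$. We study families of convex bodies $K_t$ whose boundaries move with
\begin{equation}\label{amcf}
\text{normal velocity}=-\gamma(\nu)H_\gamma .\tag{AMCF}
\end{equation}
This is the mean curvature flow of the normed space with unit ball $W$, see \cite{BP}. If $W$ is the Euclidean ball it is the usual MCF.

The Wulff shape gives the self-similar solution $\sqrt{1-2nt}\,W$. For the solution $K_t$ with $K_0=K$ we therefore define the \emph{rescaled flow}
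\[
\Phi^\tau_\gamma(K)=e^{n\tau}K_{(1-e^{-2n\tau})/2n}.
\]
Fixed points of $\Phi_\gamma$ are shrinking solitons. A nonconstant periodic orbit is a \emph{breather}: a solution which returns to a smaller copy of itself without being self-similar.

\subsection{The question of self-similarity}
In the Euclidean case Huisken proved that closed convex hypersurfaces shrink to round points \cite{Hu84}, and that the Gaussian area is a Lyapunov function for the rescaled flow \cite{Hu90}. In particular there are no breathers. Angenent, Daskalopoulos and Sesum \cite{ADS} showed that the compact invariant sets they consider consist of solitons and connecting orbits. The asymptotically cylindrical ancient flows have since been classified by Bamler and Lai \cite{BaL}.

For other norms the picture is complete only for curves, where Gage \cite{Ga} proved that convex solutions approach the Wulff shape as they shrink. For $n\ge2$, Andrews \cite{An} proved convergence to the Wulff shape for the volume preserving flow. Existence and uniqueness for \eqref{amcf} are well understood, also for \emph{crystalline} anisotropies, whose Wulff shape is a polytope \cite{BCCN,CC,CMP,GP}.

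The work closest to ours is that of Paolini and Pasquarelli \cite{PP}, who found Wulff shapes in $\R^3$ which are unstable under the rescaled flow; see also \cite{NP}. Instability of one fixed point is compatible with a gradient structure. To our knowledge it has remained open whether \eqref{amcf} has a counterpart of Huisken's monotonicity formula when $n\ge2$, and whether its singularities, even the convex ones of type I, are asymptotically self-similar.

\subsection{Convex breathers}
Our main result answers both questions in the negative.

\begin{theorem}\label{thm-main}
For every $n\ge2$ there exist an anisotropy $\gamma$ on $\R^{n+1}$, a number $\lambda\in(0,1)$, and an ancient solution $\{K_t\}_{t<0}$ of \eqref{amcf} by smooth, origin symmetric convex bodies, such that
\[
K_{\lambda^2t}=\lambda K_t\qquad\text{for all }t<0,
\]
while the bodies $K_t$ are not all homothetic to each other.
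\end{theorem}

\begin{cor}\label{cor-main}
For this anisotropy the following hold.
\begin{enumerate}[\upshape(a)]
\item No function on the set of smooth convex bodies is nonincreasing along the orbits of $\Phi_\gamma$ and constant only along the stationary ones.
\item There is a closed convex solution which shrinks to a point and has no limiting shape.
\item Its singularity is of type I. The tangent flow at the singularity is not unique, and no tangent flow is self-similar.
\end{enumerate}
\end{cor}

By Gage's theorem the restriction $n\ge2$ is necessary. We make no claim that the breathers are stable, and we do not treat the flow with normal velocity $-H_\gamma$.

\subsection{The space of convex bodies}
Our phase space is
\[
X=\{K\subset\R^{n+1}\mid K\text{ is compact, convex, has nonempty interior, and }K=-K\},
\]
with the Hausdorff metric. We take the following strategy from \cite{ADS}. One defines the rescaled flow on all convex sets, smooth or not, in a topology weak enough to give compactness. One then obtains complete orbits from continuity and a topological argument.

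We apply this to the pair $(W,K)$. Polytopes are limits of smooth Wulff shapes in $X$. Near such a limit the semiflow is governed by finitely many variables, and orbits can be computed.

\subsection{The crystalline flow}
Let $W$ be a simple polytope. Polytopes with the same facet normals as $W$ can be moved by a system of ODEs, equation \eqref{cf} below, which goes back to Taylor \cite{Ta} and, for curves, to Angenent and Gurtin \cite{AG}. We show that the rescaled system agrees with a gradient flow up to second order at $W$, but not up to third order. On a suitable polytope, whose corners are cut in a way that breaks mirror symmetry, the third order term makes a neutral mode rotate. This gives a periodic orbit.

\subsection{Persistence of the periodic orbit}
The periodic orbit survives smoothing, provided one parameter may be adjusted. Theorem~\ref{thm-main} is a consequence of the following statement, in which $h_K$ denotes the support function of $K$.

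\begin{theorem}\label{thm-robust}
For every $n\ge2$ there exist a continuous path of polytopes $W_z\in X$, with $z$ in a compact interval $I$, and a number $\delta>0$, with the following property. Let $z\mapsto\gamma_z$ be a path of anisotropies, continuous in $C^2(S^n)$, with $\sup_{S^n}|\gamma_z-h_{W_z}|<\delta$ for all $z\in I$. Then $\Phi_{\gamma_z}$ has a nonconstant periodic orbit in $X$ for some $z\in I$.
\end{theorem}

\subsection{Outline of the paper}
In section~\ref{sec-flow} we construct the semiflow on $X$ and prove a speed bound which is uniform in $\gamma$. In section~\ref{sec-poly} we introduce the crystalline flow. In section~\ref{sec-limit} we show that limits of smooth flows become polytopes after a short time and then follow the crystalline flow. Section~\ref{sec-critical} constructs the polytopes $W_z$, and section~\ref{sec-periodic} their periodic orbits. The theorems are proved in section~\ref{sec-proof}. The classical results that we use are stated in the appendix and are referred to as (A1)--(A4).

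\section{Anisotropic mean curvature flow with convex initial data}\label{sec-flow}

For a function $f$ on $S^n$ put $r[f]=\nabla^2f+f\,\mathrm{Id}$. We call a solution of \eqref{amcf} \emph{regular} if its support function $h$ is smooth and $r=r[h]$ is positive definite. In that case $H_\gamma=\tr(r[\gamma]r^{-1})$, and the flow is
\begin{equation}\label{eq-support}
\partial_th=-S,\qquad S=\tr(Br^{-1}),\qquad B=\gamma\,r[\gamma].
\end{equation}

\subsection{A uniform speed bound}
The next lemma is Tso's estimate \cite{Tso}. What matters here is that the constant does not depend on $\gamma$.

\begin{lemma}\label{lem-speed}
Let $K_t$, $0\le t\le t_1$, be a regular solution with $\rho W\subset K_t\subset\rho^{-1}W$. There is $C=C(n,\rho)$ such that $H_\gamma\le Ct^{-1/2}$. Consequently:
\begin{enumerate}[\upshape(a)]
\item $0\le h(\cdot,s)-h(\cdot,t)\le 2C(\sqrt t-\sqrt s)\,\gamma$ for $s\le t$;
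\item $K_t$ is the Minkowski sum of $C^{-1}\sqrt t\,W$ and a convex body.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Lf=\tr(Br^{-1}r[f]r^{-1})$. Then $\partial_tS=LS$, $Lh=S$, and $L\gamma\ge\gamma H_\gamma^2/n$. Put $w=S/(h-\rho\gamma/2)$, so that $\rho w/2\le H_\gamma\le w/\rho$. At a spatial maximum of $w$,
\[
\partial_tw\le w^2\Bigl(2-\frac{\rho H_\gamma}{2n}\Bigr)\le w^2\Bigl(2-\frac{\rho^2w}{4n}\Bigr).
\]
Hence $w\le C(1+t^{-1/2})$. Comparison with a shrinking Wulff shape gives $t_1\le1/(2n\rho^2)$, and the bound on $H_\gamma$ follows.

Integrating in time gives (a). The bound also implies $r[\gamma]\le Ct^{-1/2}r$, which is (b).
\end{proof}

\subsection{The semiflow}
The following facts are standard, cf.\ \cite{An,CC}. We include the argument in the form we need.

\begin{prop}\label{prop-semiflow}
Every $K\in X$ has an evolution $K_t\in X$ which is a locally uniform limit of regular solutions, is a smooth solution of \eqref{amcf} for $t>0$, and can be continued as long as it contains a fixed multiple of $W$. These evolutions form a local semiflow. The map $(\gamma,K,t)\mapsto K_t$ is continuous, where $\gamma$ carries the $C^2$ topology.
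\end{prop}

\begin{proof}
For smooth data with $r>0$, equation \eqref{eq-support} is parabolic and has a short time solution. While $K_t\supset\rho W$, Lemma~\ref{lem-speed} bounds $r^{-1}$.

To bound $r$, consider a point where its largest eigenvalue $r_{11}$ is maximal, and let a prime denote $\nabla_1$. Differentiating \eqref{eq-support} twice and commuting derivatives gives, at that point,
\[
\partial_tr_{11}\le-\tr(B''r^{-1})+2\tr(B'r^{-1}r'r^{-1})-2\tr(Br^{-1}r'r^{-1}r'r^{-1}).
\]
By Cauchy--Schwarz the right side is at most $C(\gamma)\tr r^{-1}$. So $r$ stays bounded. The equation is then uniformly parabolic and concave, and the solution continues by Krylov's estimates \cite{Kr}.

For regular solutions, the comparison principle gives two implications. First, if $K\subset\lambda\tilde K$, then $K_t\subset\lambda\tilde K_{t/\lambda^2}$. Second, if two anisotropies satisfy $B\le\lambda\tilde B$, then their flows from the same body satisfy $\tilde K_{\lambda t}\subset K_t$. Moreover, a solution which contains $\rho W$ contains $\rho W/2$ for a further time $3\rho^2/8n$.

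Nearby bodies in $X$, and nearby anisotropies, satisfy these hypotheses in both directions with $\lambda$ close to $1$. By Lemma~\ref{lem-speed}(a), regular solutions thus depend locally uniformly continuously on $(\gamma,K,t)$. The flow extends to $X$ by density.

Finally, by convexity the approximating boundaries are locally graphs with bounded gradient. These solve a uniformly parabolic quasilinear equation, so interior estimates \cite{LSU} make the limit smooth for $t>0$.
\end{proof}

\section{The space of polytopes near a crystalline Wulff shape}\label{sec-poly}

\subsection{Support vectors and the crystalline flow}
Fix a simple polytope $W_0\in X$ with unit facet normals $\nu_1,\dots,\nu_d$. For $K\in X$ and $h\in\R^d$ put
\[
\pi(K)=\bigl(h_K(\nu_i)\bigr)_{i=1}^d,\qquad P(h)=\{x\mid x\cdot\nu_i\le h_i\text{ for all }i\}.
\]
The vectors $\pi(K)$ are \emph{even}, i.e.\ they have equal entries at opposite normals. All our flows take place in the space of even vectors.

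By (A1), near $\pi(W_0)$ the volume of $P(h)$ is a polynomial $V(h)$, and $A_i(h)=\partial_iV(h)$ is the area of the $i$-th facet $F_i(h)$.

Let $W=P(g)$ with $g$ close to $\pi(W_0)$, and let $G_i=F_i(g)$. For a compact convex set $F$ parallel to $G_i$ define its perimeter
\[
p_i(F)=n\MV(F[n-1],G_i)=\frac{d}{ds}\Big|_{s=0}|F+sG_i|.
\]
The crystalline curvature of the $i$-th facet is
\[
H_i(h)=\frac{p_i(F_i(h))}{|F_i(h)|}=\frac{\partial_gA_i(h)}{A_i(h)},
\]
where $\partial_g$ is the derivative in the direction $g$. The crystalline flow and its rescaling are
\begin{align}
dh_i/dt&=-g_iH_i(h),\tag{CF}\label{cf}\\
dh_i/d\tau&=nh_i-g_iH_i(h).\tag{RCF}\label{rcf}
\end{align}

\subsection{Expansion at the Wulff shape}
Products of vectors are taken componentwise. Put $h=g(1+u)$ and write
\[
A(h)/A(g)=1+s_1(u)+\dots+s_n(u),
\]
with $s_k$ homogeneous of degree $k$. We set $s_0=1$, and $s_k=0$ for $k>n$. As $A$ is homogeneous of degree $n$, we have $\partial_gA(h)=A(g)\sum(n-k)s_k$. So \eqref{rcf} becomes $\dot u=nu+\sum ks_k/\sum s_k$, that is,
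\begin{equation}\label{eq-expansion}
\dot u=\cL u+Q(u)+\bigl(3s_3-3s_1s_2+s_1^3\bigr)(u)+O(|u|^4),
\end{equation}
where
\[
\cL=n+s_1,\qquad Q=2s_2-s_1^2.
\]
Here $s_1^2$ and $s_1^3$ are componentwise powers of the vector $s_1(u)$.

With the bilinear form $\langle u,v\rangle=\sum g_iA_i(g)u_iv_i$, Taylor's formula gives
\begin{equation}\label{eq-symmetric}
\langle v,s_k(u)\rangle=\frac1{k!}D^{k+1}V(g)[gv,gu,\dots,gu].
\end{equation}
Thus every $s_k$ is a gradient, and $s_1$ is self-adjoint. Up to a shift, $s_1$ is the polytope version of Hilbert's operator in Brunn--Minkowski theory, cf.\ \cite{KM}.

\subsection{Facets minimize the ratio of perimeter to area}
The role of the following property in crystalline flows was identified in \cite{BNP}. We need a quantitative form of it.

\begin{lemma}\label{lem-cheeger}
There are a neighborhood $\cV$ of $\pi(W_0)$ and an open cone $\cU\supset\cV$ with the following property. If $g\in\cV$, $h\in\cU$, and $F'\subset F=F_i(h)$ is compact and convex with $|F'|>0$, then
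\[
\frac{p_i(F')}{|F'|}\ge H_i(h)\Bigl(1+\frac{|F|-|F'|}{2n|F|}\Bigr).
\]
\end{lemma}

\begin{proof}
Both sides scale in the same way, so we may assume $h$ is close to $g$. Then $H=H_i(h)$ is close to $n$. Put $x=(|F'|/|F|)^{1/n}$. Since $1-x\ge(1-x^n)/n$, it suffices to show
\[
p_i(F')/|F'|\ge H\bigl(1+\tfrac12(1-x)\bigr).
\]

If $x\le\frac12$, Minkowski's inequality (A2) gives
\[
p_i(F')/|F'|\ge\frac nx\bigl(|G_i|/|F|\bigr)^{1/n}\ge\tfrac32H.
\]

Let $x\ge\frac12$, and fix $k<1$ close to $1$. If $h$ is close enough to $g$, then $h-kg$ is a positive multiple of a vector near $g$. By (A1), $F=kG_i+F''$ with $F''$ convex. By (A2),
\begin{align*}
k\MV(F'[n-1],G_i)&=\MV(F'[n-1],F)-\MV(F'[n-1],F'')\\
&\ge x^{n-1}|F|-\MV(F[n-1],F'')\\
&=k\MV(F[n-1],G_i)-(1-x^{n-1})|F|.
\end{align*}
With $\theta=n/(kH)$ this reads
\[
\frac{p_i(F')}{|F'|}\ge H\Bigl(\frac1x-(\theta-1)\frac{1-x^{n-1}}{x^n}\Bigr).
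\]
We can arrange $|\theta-1|\le2^{-n}/(n-1)$. Then the bracket is at least $1+(1-x)/2x$.
\end{proof}

We take $\cU$ so narrow that its closure, minus the origin, lies in the cone of (A1).

\section{The semiflow near a crystalline anisotropy}\label{sec-limit}

That smooth flows converge to crystalline ones is known in great generality \cite{CMP,GP}. We need to know in addition that bodies near a polytope become polytopes, and we give a direct proof of both facts.

\subsection{Limit flows}
Let $W=P(g)$ with $g\in\cV$. Let $\gamma_k$ be anisotropies, with Wulff shapes $W^k$, which converge uniformly to $\gamma=h_W$. Let $K^k_t$, $0\le t\le t_1$, be regular solutions for $\gamma_k$ with $\rho W_0\subset K_t^k\subset\rho^{-1}W_0$. By Lemma~\ref{lem-speed}(a), a subsequence converges uniformly to a family $K_t\in X$. We call $K_t$ a \emph{limit flow}.

We write $h(t)=\pi(K_t)$ and assume $h(t)\in\cU$. Let $F_i(t)$ be the facets of $P(h(t))$, and let $F_i'(t)=K_t\cap F_i(t)$ be the corresponding faces of $K_t$. Lemma~\ref{lem-speed} passes to the limit. Hence $h_i$ is nonincreasing, and for $t>0$ it is locally Lipschitz and $|F_i'(t)|>0$.

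\begin{lemma}\label{lem-facet}
For almost every $t$ one has $-h_i'(t)\,|F_i'(t)|\ge g_i\,p_i(F_i'(t))$.
\end{lemma}

\begin{proof}
Let $J\subset(0,t_1]$ be a compact interval and $U\subset S^n$ an open cap centered at $\nu_i$. By (A3), the points of $\partial K_t^k$ with $t\in J$ and normal in $U$ sweep out a set of volume
\[
n\int_J\int_U\gamma_k\,d\MS(K^k_t[n-1],W^k)\,dt.
\]
All limit points of these sets lie in the compact set $E_U$ of points that belong to some $\partial K_t$, $t\in J$, and have an outer normal in $\bar U$ there. By Fatou's lemma and (A3),
\[
|E_U|\ge n\int_J\int_U\gamma\,d\MS(K_t[n-1],W)\,dt\ge\int_Jg_i\,p_i(F_i'(t))\,dt.
\]

As $U$ shrinks to $\nu_i$, the sets $E_U$ decrease to $\bigcup_{t\in J}F_i'(t)$. With countably many exceptions, a hyperplane orthogonal to $\nu_i$ contains $F_i'(t)$ for at most one $t$. So this union has volume $-\int_J|F_i'|\,h_i'\,dt$. Since $J$ is arbitrary, the lemma follows.
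\end{proof}

\subsection{Collapse onto the space of polytopes}
We measure the distance of $K_t$ from the polytopes by the volume deficit
\[
D(t)=V(h(t))-|K_t|\ge0.
\]

\begin{prop}\label{prop-collapse}
There is $C=C(W_0,\rho)$ such that for $t\ge CD(0)^{1/(n+1)}$ one has $K_t=P(h(t))$, and $h(t)$ solves \eqref{cf}.
\end{prop}

\begin{proof}
Write $P=P(h(t))$. By (A3), a regular solution loses volume at the rate $n(n+1)\MV(K^k_t[n-1],W^k,W^k)$. This passes to the limit. Since $K_t\subset P$,
\[
-\frac d{dt}|K_t|\le n(n+1)\MV(P[n-1],W,W)=\partial_g^2V(h)=\sum_i g_iH_i(h)|F_i|.
\]
Hence, for almost every $t$,
\begin{equation}\label{eq-Dprime}
D'\le\sum_i|F_i|\bigl(h_i'+g_iH_i(h)\bigr).
\end{equation}
Lemmas~\ref{lem-facet} and \ref{lem-cheeger} give
\begin{equation}\label{eq-each}
|F_i|\bigl(h_i'+g_iH_i(h)\bigr)\le-c\,(|F_i|-|F_i'|)\le0 .
\end{equation}

We now compare $\Sigma=\sum_i(|F_i|-|F'_i|)$ with $D$. Suppose $D>0$, and let $\ell>0$ be the least number with $(1-\ell)P\subset K_t$.

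Every point of $P\setminus K_t$ has the form $sq$ with $1-\ell<s\le1$ and $q\in F_i\setminus F_i'$ for some $i$. Therefore $D\le C\ell\,\Sigma$.

On the other hand there is $q\in P$ with $(1-\ell)q\in\partial K_t$. Let $a=a(W_0,\rho)$ be the radius of a ball about the origin contained in $K_t$. The ball of radius $a\ell/2$ about $(1-\ell/2)q$ lies in $P$, and it lies beyond any supporting hyperplane of $K_t$ at $(1-\ell)q$. Therefore $D\ge c\,\ell^{n+1}$.

Together these give $\Sigma\ge cD^{n/(n+1)}$, so $(D^{1/(n+1)})'\le-c$ while $D>0$. This proves the first claim. Once $D$ vanishes, \eqref{eq-Dprime} and \eqref{eq-each} force $h_i'=-g_iH_i(h)$ for every $i$.
\end{proof}

\subsection{Shadowing crystalline orbits}
Let $z\mapsto g(z)\in\cV$ be continuous and put $W_z=P(g(z))$. For a triple $p=(h,T,z)$ let $h^p(\tau)$, $0\le\tau\le T$, be the solution of \eqref{rcf} with $g=g(z)$ and $h^p(0)=h$.

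\begin{prop}\label{prop-shadow}
Let $\mathcal B$ be a compact set of triples with $T>0$ for which $h^p$ exists in $\cU$ on $[0,T]$. For every $\eps>0$ there are $\eta\in(0,\eps)$ and $\delta>0$ with the following property. Suppose $p\in\mathcal B$, the anisotropy $\gamma$ satisfies $\sup|\gamma-h_{W_z}|<\delta$, and $K\in X$ satisfies
\[
(1-\eta)P(h)\subset K\subset P(h).
\]
Then $\Phi_\gamma^\tau(K)$ exists for $0\le\tau\le T$, and
\[
|\pi(\Phi_\gamma^\tau K)-h^p(\tau)|\le\eps\quad(0\le\tau\le T),\qquad
(1-\eta)P\bigl(\pi(\Phi^T_\gamma K)\bigr)\subset\Phi^T_\gamma K .
\]
\end{prop}

\begin{proof}
Since $T$ is bounded on $\mathcal B$, we may undo the rescaling. Let $\hat h^p(t)$, $0\le t\le t_p$, be the corresponding solutions of \eqref{cf}. Choose $\rho$, and decrease $\eps$, so that every vector $k$ within $2\eps$ of some $\hat h^p(t)$ lies in $\cU$ and satisfies $4\rho W_0\subset P(k)\subset(4\rho)^{-1}W_0$. The constants below do not depend on $\eta$.

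Fix a small $\eta$ and suppose that no $\delta$ works. Then there are counterexamples $p_k\to p$, $\gamma_k\to h_{W_z}$ and $K^k$. Let $[0,t_k]$ be the largest subinterval of $[0,t_{p_k}]$ on which
\begin{equation}\label{eq-exit}
K_t^k\supset2\rho W_0\quad\text{and}\quad|\pi(K_t^k)-\hat h^{p_k}(t)|\le\eps .
\end{equation}
By Lemma~\ref{lem-speed}(a) we have $t_k\ge t_*>0$, with $t_*$ independent of small $\eta$. Each $K^k_t$ is a limit of regular solutions. So along a subsequence $t_k\to t_\infty$, and $K_t^k$ converges to a limit flow $K_t$ on $[0,t_\infty]$ with $D(0)\le C\eta$.

Put $s=C\eta^{1/(n+1)}$. We require $s<t_*$. For $t\le s$, Lemma~\ref{lem-speed}(a) gives $|\pi(K_t)-\hat h^p(t)|\le C(\eta+\sqrt s)$. For $t\ge s$, Proposition~\ref{prop-collapse} shows that $K_t$ is a polytope moving by \eqref{cf}. By Gronwall's inequality the same bound holds on $[0,t_\infty]$, with a larger $C$. We choose $\eta$ so that this bound is less than $\eps/2$.

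Then $K_{t_\infty}=P(\pi(K_{t_\infty}))\supset4\rho W_0$. For large $k$ both conditions in \eqref{eq-exit} therefore hold with room to spare at $t_k$, so $t_k=t_{p_k}$. Moreover $K^k_{t_k}$ and $P(\pi(K^k_{t_k}))$ have the same limit, so $(1-\eta)P(\pi(K^k_{t_k}))\subset K^k_{t_k}$ for large $k$. Thus these were not counterexamples.
\end{proof}

\section{A critical polytope}\label{sec-critical}

The goal of this section is the following proposition. A symmetry of a polytope permutes its facets, and so acts on the vectors $u$.

\begin{prop}\label{prop-critical}
For every $n\ge2$ there is an analytic path of simple polytopes $W_z\in X$, for $z$ near some $z_0$, which have the same facet normals and are all invariant under an orthogonal map $R$. On even vectors it has the following properties.
\begin{enumerate}[\upshape(a)]
\item At $z=z_0$ the space $E=\ker\cL$ has dimension two. It is spanned by the real and imaginary parts of a vector $\psi$ with $R\psi=\omega\psi$, where $\omega$ is a root of unity of order $m\ge5$.
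\item For $z$ near $z_0$ this eigenvalue continues as a real double eigenvalue $\mu(z)$ of $\cL$, and $\mu'(z_0)\ne0$.
\item At $z=z_0$ one has $\Im D^3V(g)[g\bar\psi^2,g\psi,g\psi]\ne0$.
\end{enumerate}
\end{prop}

We first construct a polytope in $\R^3$ for which $s_1$ has the eigenvalue $-n$, and then take a product. We use normals that are not of unit length. This affects neither $u$, nor $s_k$, nor the form in \eqref{eq-symmetric}.

\subsection{A truncated trapezohedron}
Let $m\ge5$ be odd, and put $\beta=\pi/m$ and $\kappa=\tan^2(\beta/2)$. Define
\[
\xi_j=(\cos j\beta,\sin j\beta,(-1)^j)\quad(j\in\Z/2m),\qquad\xi_\pm=(0,0,\pm1),
\]
and for $\kappa<z<1$ let
\[
T_z=\{x\in\R^3\mid\xi_j\cdot x\le1,\ \xi_\pm\cdot x\le z\}.
\]
For $m=5$ this is combinatorially a dodecahedron. Since $\xi_{j+m}=-\xi_j$, the polytope is origin symmetric. It is invariant under the orthogonal map $R$ with $R\xi_j=\xi_{j+1}$, and under the reflection which sends $\xi_j$ to $\xi_{-j}$.

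Write the points in the plane of facet $0$ as $(1-y,s,y)$. For $0<j<m$, the constraints with indices $\pm j$ read
\begin{align*}
|s|&\le(1-y)\tan(j\beta/2)&&\text{for even }j,\\
|s|&\le\tan(j\beta/2)+y\cot(j\beta/2)&&\text{for odd }j.
\end{align*}
Among these the binding one is $j=1$ for $y\le\kappa$, and $j=2$ for $y\ge\kappa$. So facet $0$ is the pentagon
\[
-\kappa\le y\le z,\qquad|s|\le\min\bigl\{\sqrt\kappa+y/\sqrt\kappa,\ (1-y)\tan\beta\bigr\}.
\]
Its neighbors are the facets $\pm1$, $\pm2$ and the top, and $T_z$ is simple. Its area in the coordinates $(s,y)$ is
\[
A=\Delta\tan\beta,\qquad\Delta=1-\kappa^2-(1-z)^2 .
\]
Moving the neighbors, we find
\[
w_1:=\frac{\partial\log A}{\partial h_{\pm1}}=\frac{2\kappa}{A\sin\beta},\qquad
w_2:=\frac{\partial\log A}{\partial h_{\pm2}}=\frac{z-\kappa}{A\sin2\beta}.
\]

\subsection{Its spectrum}
For $q\not\equiv0\pmod m$, the vector with entries $u_j=e^{iqj\beta}$ and $u_\pm=0$ is an eigenvector of $s_1$, by symmetry. For $q=1$ it is a translation, so its eigenvalue is $0$. This determines the diagonal entry of $s_1$, and the eigenvalues are
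\[
\sigma_q=2w_1(\cos q\beta-\cos\beta)+2w_2(\cos2q\beta-\cos2\beta).
\]
The eigenvector is even when $q$ is even. For $q=m-1$ we obtain
\begin{equation}\label{eq-sigma}
\sigma_*:=\sigma_{m-1}=-4w_1\cos\beta=-\frac{2(1-\kappa)^2}{\Delta}.
\end{equation}
For $q=2,4,\dots,m-3$ we have
\[
\sigma_q-\sigma_*=2(\cos q\beta+\cos\beta)\bigl(w_1-2w_2(\cos\beta-\cos q\beta)\bigr).
\]
This vanishes only if
\begin{equation}\label{eq-exc1}
z=\kappa+\frac{2\kappa\cos\beta}{\cos\beta-\cos q\beta}.
\end{equation}

It remains to consider the two dimensional space of $R$-invariant vectors. The constant vector has eigenvalue $2$. The top facet is a regular polygon of inradius $1-z$, so the diagonal entries of $s_1$ on this space are $2-zA'(z)/A$ and $-2z/(1-z)$. The other eigenvalue is therefore
\[
\sigma_0=-\frac{2z(1-\kappa^2)}{(1-z)\Delta}.
\]
It equals $\sigma_*$ only if
\begin{equation}\label{eq-exc2}
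z=(1-\kappa)/2 .
\end{equation}

\begin{lemma}\label{lem-m}
If $m$ is large, there is $z_*\in(\kappa,1)$ at which $\sigma_*=-n$ and $d\sigma_*/dz\ne0$, and at which the eigenvalue $-n$ has multiplicity exactly two on even vectors.
\end{lemma}

\begin{proof}
By \eqref{eq-sigma} we must take
\[
z_*=1-\bigl(1-\kappa^2-2(1-\kappa)^2/n\bigr)^{1/2}.
\]
This lies in $(\kappa,1)$ as soon as $(n+1)\kappa<1$. The derivative of $\sigma_*$ does not vanish for $z<1$.

As $m\to\infty$, $z_*$ tends to $1-\sqrt{1-2/n}$. This limit is $1$ for $n=2$. It is irrational for $n\ge3$, because $n(n-2)$ is not a square.

The value \eqref{eq-exc2} tends to $1/2$. The value \eqref{eq-exc1} decreases in $q$, and tends to $1/(q^2-1)$ for fixed $q$. So the exceptional values accumulate only at rational numbers in $[0,1/2]$. For large $m$ they all differ from $z_*$.
\end{proof}

We fix such an $m$, and put $\omega=e^{i(m-1)\beta}=-e^{-i\beta}$. This root of unity has order $m$.

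\subsection{Cutting the corners}
For each $j$, the facets with normals $\xi_j$, $\xi_{j+2}$ and $\xi_{(-1)^j}$ meet in a vertex of $T_z$. Here $\xi_{(-1)^j}$ stands for $\xi_+$ or $\xi_-$. We cut off this vertex by a new facet with normal
\[
\xi_j^c=2\xi_j+\xi_{j+2}+\xi_{(-1)^j}.
\]
The unequal coefficients destroy the mirror symmetry, but preserve the symmetries $R$ and $-\mathrm{Id}$.

If $h_j^c$ is the support number of the new facet, the depth of the cut is the linear function
\[
\ell_j(h)=2h_j+h_{j+2}+h_{(-1)^j}-h_j^c .
\]
Each cut removes a simplex, so the volume polynomial becomes
\begin{equation}\label{eq-volume}
V=V^0-C_0\sum_j\ell_j^3 ,
\end{equation}
where $V^0$ is the volume polynomial of $T_z$ and $C_0>0$. Let $T_{z,\eps}$ be the polytope in which all cuts have depth $\eps$. Its new facets have support number $g^c=3+z-\eps$.

Consider the equation $s_1u=\sigma u$ for $T_{z,\eps}$, with $\sigma$ near $-n$. The area of a new facet is proportional to $\ell_j^2$. On the new facets the equation therefore says
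\begin{equation}\label{eq-corner}
\ell_j(gu)=\tfrac12\sigma\eps\,u_j^c,\qquad\text{i.e.}\qquad
u_j^c=\frac{2u_j+u_{j+2}+zu_{(-1)^j}}{g^c+\sigma\eps/2}.
\end{equation}
On an old facet, \eqref{eq-volume} changes the area by $O(\eps^2)$. It changes the first variation of the area by a sum of terms $O(\eps)\,\ell_j(gu)$, and these are $O(\eps^2)$ by \eqref{eq-corner}.

After eliminating $u^c$ we thus recover the eigenvalue problem for $T_z$, up to an error $O(\eps^2)$ which is analytic and commutes with $R$. On the vectors with $u_j=\omega^j$ it is a single equation $\sigma=\sigma_*(z)+O(\eps^2)$. Its root is an eigenvalue of a self-adjoint operator, hence real.

Fix a small $\eps>0$. By Lemma~\ref{lem-m} and the implicit function theorem, there is $z_0$ near $z_*$ at which this eigenvalue of $T_{z,\eps}$ crosses $-n$ transversally, and has multiplicity exactly two on even vectors. Its eigenvector $\psi$ is given by
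\[
\psi_j=\omega^j,\qquad\psi_\pm=0,\qquad\psi_j^c=\omega^j\,\frac{2+\omega^2}{g^c-n\eps/2}.
\]

\begin{lemma}\label{lem-chiral}
For $T_{z_0,\eps}$ one has $\Im D^3V[g\bar\psi^2,g\psi,g\psi]\ne0$.
\end{lemma}

\begin{proof}
The polynomial $V^0$ is invariant under $j\mapsto-j$, which conjugates the entries $\omega^j$. So its contribution is real. The remaining terms of \eqref{eq-volume} contribute
\[
-6C_0\sum_j\ell_j(g\bar\psi^2)\,\ell_j(g\psi)^2 .
\]
We have $\ell_j(g\psi)=-n\eps\psi_j^c/2$ and $\ell_j(g\bar\psi^2)=\bar\omega^{2j}(2+\bar\omega^4)-g^c(\bar\psi^c_j)^2$. Each summand therefore equals
\[
\frac{n^2\eps^2}4\left[\frac{(2+\bar\omega^4)(2+\omega^2)^2}{(g^c-n\eps/2)^2}-g^c|\psi_0^c|^4\right].
\]
Finally $\omega^2=e^{i\theta}$ with $\theta=-2\beta$, and
\[
\Im\bigl[(2+e^{-2i\theta})(2+e^{i\theta})^2\bigr]=4\sin\theta\,(1-\cos\theta)\ne0 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop-critical}}
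Let
\[
W_z=T_{z,\eps}\times[-1,1]^{n-2},
\]
and let $R$ act trivially on the intervals. The volume polynomial of $W_z$ is the product of those of the factors. The even vectors split into two subspaces that are invariant under $s_1$.

The first consists of vectors supported on the facets coming from $T_{z,\eps}$ which preserve volume to first order. There $s_1$ acts as it does for $T_{z,\eps}$.

The second consists of vectors which take one value $u_l$ on all facets coming from the $l$-th factor. If $d_l$ is the dimension of that factor, then $(s_1u)_l=\sum_kd_ku_k-u_l$. The eigenvalues on this subspace are $n$ and, if $n>2$, also $-1$.

Since $\cL=n+s_1$, this proves (a) and (b). The three vectors in (c) do not move the facets coming from the intervals, so (c) follows from Lemma~\ref{lem-chiral}.\qed

\section{Periodic orbits of the crystalline flow}\label{sec-periodic}

From now on $W_z$ is the path in Proposition~\ref{prop-critical}, $g(z)=\pi(W_z)$, and the polytope $W_0$ of section~\ref{sec-poly} is $W_{z_0}$. We use $\mu=\mu(z)$ as the parameter. For $u=h/g(z)-1$, write the orthogonal projection of $u$ to $E$ as $v=\zeta\psi+\bar\zeta\bar\psi$. This defines $\zeta=\zeta(h,z)\in\C$.

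\subsection{The flow on the center manifold}
By (A4), equation \eqref{rcf} has an $R$-invariant center manifold, which is a graph over the variables $(\zeta,\mu)$. The reduced vector field commutes with $\zeta\mapsto\omega\zeta$. Since $m\ge5$, it has the form
\begin{equation}\label{eq-normal}
\dot\zeta=\mu\zeta+c(\mu)|\zeta|^2\zeta+O(|\zeta|^4).
\end{equation}

\begin{lemma}\label{lem-imc}
$\Im c(0)\ne0$.
\end{lemma}

\begin{proof}
Let $\mu=0$. By symmetry, $Q(v)\perp E$ for $v\in E$. So the center manifold is $u=v+w+O(|v|^3)$, where $w=-\cL^{-1}Q(v)\in E^\perp$.

Test the cubic part of the reduced vector field against $v'\in E$. By \eqref{eq-expansion} the result is
\[
N=\langle v',DQ(v)w\rangle+\langle v',(3s_3-3s_1s_2+s_1^3)(v)\rangle .
\]
We have $s_1(v)=-nv$, $s_1(v')=-nv'$, and $s_1(w)=-nw-Q(v)$. Using the symmetry \eqref{eq-symmetric} of $s_2$, we get
\begin{align*}
\langle v',DQ(v)w\rangle&=2\langle w,Ds_2(v)v'\rangle+2n\langle vv',-nw-Q(v)\rangle\\
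&=\langle w,DQ(v)v'\rangle-2n\langle vv',Q(v)\rangle .
\end{align*}
Since $Q(v)=2s_2(v)-n^2v^2$, it follows that
\[
N=\langle w,DQ(v)v'\rangle+\langle v',3s_3(v)+n^3v^3\rangle-n\langle v',v\,s_2(v)\rangle .
\]

The first two terms are the derivative, in the direction $v'$, of
\[
-\tfrac12\langle\cL^{-1}Q(v),Q(v)\rangle+\tfrac14\langle v,3s_3(v)+n^3v^3\rangle .
\]
This is a real, $R$-invariant quartic polynomial on $E$. As $m\ge5$, it is a real multiple of $|\zeta|^4$. So it contributes a real number to $c(0)$.

To find the contribution of the last term, take $v'=\bar\psi$ and collect the coefficient of $|\zeta|^2\zeta$. Writing $s_2(\cdot,\cdot)$ for the polarization of $s_2$, this coefficient is
\[
-2n\langle|\psi|^2,s_2(\psi,\bar\psi)\rangle-n\langle\bar\psi^2,s_2(\psi,\psi)\rangle .
\]
The first summand is real. By \eqref{eq-symmetric} we conclude that
\[
\langle\psi,\bar\psi\rangle\,\Im c(0)=-\frac n2\,\Im D^3V(g)[g\bar\psi^2,g\psi,g\psi],
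\]
which is not zero by Proposition~\ref{prop-critical}(c).
\end{proof}

\subsection{A nondegenerate periodic orbit}
For $r_0>0$ and $p=(h,T,z)$ define
\[
G(p)=\bigl(h^p(T)-h,\ \zeta(h,z)-r_0\bigr).
\]
This is a smooth map between real vector spaces of the same dimension.

\begin{prop}\label{prop-periodic}
For all small $r_0>0$ the map $G$ has a zero $p_0$, with $T>0$, at which $DG$ is invertible. The periodic orbit $h^{p_0}$ is not constant. As $r_0\to0$ it converges uniformly to $g(z_0)$, and its parameter $z$ converges to $z_0$.
\end{prop}

\begin{proof}
Write $c(0)=a+ib$, so that $b\ne0$. Substitute $\zeta=r_0\varrho e^{i\vartheta}$ and $\mu=r_0^2\alpha$ in \eqref{eq-normal}. For $\varrho$ near $1$ and bounded $\alpha$ we find $\dot\vartheta=r_0^2(b\varrho^2+O(r_0))\ne0$, and
\[
\frac{d\varrho}{d\vartheta}=\frac{\alpha+a\varrho^2}{b\varrho}+O(r_0).
\]
The error is $O(r_0)$ in $C^1$ with respect to $(\varrho,\alpha)$.

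Let $\Pi(\alpha,r_0)$ be the value at $\vartheta=2\pi$ of the solution with $\varrho(0)=1$. Then $\Pi(-a,0)=1$. Moreover $\partial_\alpha\Pi(-a,0)=y(2\pi)$, where $y'=(2ay+1)/b$ and $y(0)=0$, and this is not zero. So for small $r_0$ there is $\alpha$ near $-a$ with $\Pi=1$ and $\partial_\alpha\Pi\ne0$. This gives a periodic orbit which winds once around $\zeta=0$, and hence the zero $p_0$.

Suppose $(\delta h,\delta T,\delta z)\in\ker DG(p_0)$. Adjoin the equation $\dot z=0$ to \eqref{rcf}, and consider the solution of the variational equation starting at $(\delta h,\delta z)$. After one period it returns to its initial value, up to a multiple of the vector field. Its class in the normal bundle of the center manifold is therefore periodic.

For small $r_0$, the equation on the normal bundle is a uniformly small perturbation of $\dot w=\cL w$ on $E^\perp$. That equation is hyperbolic, so the perturbed one has no nonzero bounded solution on $\R$. Hence $(\delta h,\delta z)$ is tangent to the center manifold.

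Now $\delta\zeta=0$, and $\partial_\alpha\Pi\ne0$ forces $\delta z=0$. It follows that $\delta h=0$, and then $\delta T=0$.
\end{proof}

\section{Periodic orbits for smooth anisotropies}\label{sec-proof}

\subsection{Proof of Theorem~\ref{thm-robust}}
Fix $r_0$ small and let $\Lambda=DG(p_0)$. Choose a closed ball $\mathcal B$ about $p_0$, of radius $b_0$, so small that for all $p\in\mathcal B$ the following hold:
\begin{itemize}
\item $|p-\Lambda^{-1}G(p)-p_0|\le b_0/2$;
\item $T>0$, $g(z)\in\cV$, and $h^p$ stays in $\cU$;
\item $\frac34W_0\subset P(h^p(\tau))\subset\frac32W_0$ for $0\le\tau\le T$;
\item the set $h^p([0,T])$ has diameter at least some fixed $d_0>0$.
\end{itemize}
Let $I$ be the range of $z$ on $\mathcal B$. Take $\eps>0$ small, with $\|\Lambda^{-1}\|\eps\le b_0/2$ and $2\eps<d_0$. Let $\eta$ and $\delta$ be given by Proposition~\ref{prop-shadow}, and let $\gamma_z$ be a path as in the theorem.

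Put
\[
Y=\{L\in X\mid\tfrac12W_0\subset L\subset2W_0\}.
\]
Through support functions, $Y$ is a compact convex subset of $C(S^n)$. For $p=(h,T,z)\in\mathcal B$ and $L\in Y$ define
\begin{align*}
K&=\operatorname{conv}\bigl((1-\eta)P(h)\cup(L\cap P(h))\bigr),\\
L'&=\Phi^T_{\gamma_z}(K),\\
p'&=p-\Lambda^{-1}\bigl(\pi(L')-h,\ \zeta(h,z)-r_0\bigr).
\end{align*}
Since $(1-\eta)P(h)\subset K\subset P(h)$, Proposition~\ref{prop-shadow} applies. It shows that $L'$ is defined, that $|\pi(L')-h^p(T)|\le\eps$, and that
\begin{equation}\label{eq-sandwich}
(1-\eta)P(\pi(L'))\subset L'\subset P(\pi(L')).
\end{equation}
Hence $p'\in\mathcal B$, and $L'\in Y$ if $\eps$ is small enough.

The body $K$ depends continuously on $(h,L)$, because all bodies involved contain a fixed ball. By Proposition~\ref{prop-semiflow}, $(p,L)\mapsto(p',L')$ is therefore a continuous map of $\mathcal B\times Y$ into itself. By Schauder's theorem it has a fixed point.

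At the fixed point $L=L'$ and $\pi(L)=h$. So \eqref{eq-sandwich} gives $(1-\eta)P(h)\subset L\subset P(h)$, and this implies $K=L$. We conclude that
\[
\Phi^T_{\gamma_z}(L)=L .
\]
The orbit of $L$ is not constant, because $\pi(\Phi_{\gamma_z}^\tau L)$ stays within $\eps$ of $h^p(\tau)$ and $2\eps<d_0$.\qed

\subsection{Proof of Theorem~\ref{thm-main}}
Average $h_{W_z}$ over rotations, using a smooth probability density on $\mathrm{SO}_{n+1}$ concentrated near the identity, and add a small positive constant. This gives a path $\gamma_z$ as in Theorem~\ref{thm-robust}. Let $\gamma$ be an anisotropy on this path with a nonconstant periodic orbit $L_\tau$, $\tau\in\R$, of period $T$. Put
\[
K_t=e^{-n\tau}L_\tau,\qquad t=-e^{-2n\tau}/2n .
\]
This is an ancient solution, and it is smooth by Proposition~\ref{prop-semiflow}. It satisfies $K_{\lambda^2t}=\lambda K_t$ with $\lambda=e^{-nT}$.

Suppose all $K_t$ were homothetic. By origin symmetry, $K_t=f(t)K_{-1}$. Then \eqref{amcf} makes $ff'$ constant. As $f(t)\to0$ for $t\to0$, we get $f(t)=\sqrt{-t}$. So $L_\tau$ would be constant, a contradiction.\qed

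\subsection{Proof of Corollary~\ref{cor-main}}
A function which is nonincreasing along a periodic orbit is constant on it. This gives (a).

The bodies $K_t$, normalized to unit volume, are periodic in $\log(-t)$ and not constant. This gives (b).

By periodicity and smoothness, the curvature of $\partial K_t$ is at most $C(-t)^{-1/2}$. The parabolic dilations $s^{-1}K_{s^2t}$ depend periodically on $\log s$. Hence the tangent flows at the origin are exactly these dilations. They are not all equal, and none of them is self-similar. This gives (c).\qed

\appendix

\section{Classical facts}

For (A1)--(A3) see \cite[\S2.4, \S5.1, \S7.2]{Sch}. We write $K[j]$ for $j$ copies of $K$.

\subsection*{(A1) Simple polytopes}
Let $W_0$ be a simple polytope. The vectors $h$ for which $P(h)$ has the same normal fan as $W_0$ form an open convex cone. On this cone $P(h+h')=P(h)+P(h')$, and the same holds facet by facet. The volume is a homogeneous polynomial $V(h)$ of degree $n+1$. For unit normals, $\partial_iV(h)=|F_i(h)|$.

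\subsection*{(A2) Mixed volumes}
The mixed volume $\MV$ is symmetric, Minkowski linear, monotone and continuous in its arguments. In $\R^n$, Minkowski's inequality states that
\[
\MV(F[n-1],G)\ge|F|^{(n-1)/n}|G|^{1/n}.
\]

\subsection*{(A3) Mixed area measures}
For convex bodies $K,W\subset\R^{n+1}$, the measure $\MS(K[n-1],W)$ on $S^n$ depends weakly continuously on $(K,W)$, and
\[
\int h_W\,d\MS(K[n-1],W)=(n+1)\MV(K[n-1],W,W).
\]
Its mass at a point $\nu$ is $\MV(F[n-1],G)$, where $F$ and $G$ are the faces of $K$ and $W$ with outer normal $\nu$. If both bodies are smooth with positive curvature and $\gamma=h_W$, then $n\,\MS(K[n-1],W)$ is the push-forward of $H_\gamma\,dA$ under the Gauss map of $K$.

\subsection*{(A4) Center manifolds}
Consider a smooth family of vector fields on a Euclidean space, depending on a parameter $\mu$, which vanish at the origin and commute with a finite group of isometries. Suppose the linearization at $\mu=0$ is self-adjoint with kernel $E$. Then for every $k$ there is a locally invariant $C^k$ manifold which is a graph over a neighborhood of the origin in $E\times\R$. It is tangent to $E\times\R$, contains the nearby equilibria, and is invariant under the group. See \cite{Ca,Ru}.

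\end{document}
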